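\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Fisher--Hartwig asymptotics for moment determinants on planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Fisher--Hartwig formula for positive weights from the circle and the interval to finite unions of analytic arcs in the plane. The set may be disconnected and may have corners, free ends and junctions of any order. An exact identity converts the moment determinant into a Fredholm determinant, which is then compared with a matrix Wiener--Hopf determinant at each vertex. The exponent is an explicit sum over the vertices. At a junction it can involve several length scales, and it need not be quadratic in the jump parameters.
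\end{abstract}

\section{Introduction}

Toeplitz matrices and Hankel moment matrices are the Gram matrices of the monomials on a circle and on an interval. In this paper we consider such Gram matrices on a finite graph drawn in the plane. We prove an exact identity for their determinants and use it to find the asymptotics up to a factor $1+o(1)$.

We begin with the notation. Let $\Sigma\subset\C$ be a finite union of \emph{edges}. An edge is an arc whose arclength parametrization $z(x)$, $0\le x\le L$, is analytic and injective in a neighborhood of $[0,L]$. Edges meet only at their endpoints, the \emph{vertices}, and they leave a common vertex in distinct directions. A \emph{Fisher--Hartwig weight} is a function which, on an edge from $v$ to $v'$, has the form
\[
w=x^{2\alpha_v}(L-x)^{2\alpha_{v'}}w_0(x),\qquad \alpha_v>-1/2,
\]
with $w_0$ positive and analytic on $[0,L]$. Vertices can be inserted anywhere, so $w$ may have zeros, poles and jumps at any finite set of points. The moment matrices are
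\[
M_N[w]=\Big(\int_\Sigma z^k\bar z^j\,w(z)\,|dz|\Big)_{j,k=0}^{N-1}.
\]

Let $U$ be the unbounded component of the complement of $\Sigma$. We write $\oint$ for integration over $\partial U$, each edge being counted once for each of its sides that lies in $U$. Widom's constant $\nu_k$ is the minimum of $\oint|f|^2w\,|dz|$ over functions $f=z^k+O(z^{k-1})$ in the weighted Hardy class of $U$ (see Section 2). These constants are computed in \cite{W1}. If $\Sigma$ is connected, with equilibrium measure $\mu$, then
\begin{equation}\label{nu}
\prod_{k=0}^{N-1}\nu_k=(\operatorname{cap}\Sigma)^{N^2}(2\pi F)^N,\qquad F=\exp\int\log w\,d\mu .
\end{equation}

Suppose the edges at $v$ have directions $\pi\theta_1<\dots<\pi\theta_m<\pi\theta_1+2\pi$, and $w\sim c_j|z-v|^{2\alpha_v}$ on the $j$th edge. Put
\[
\theta_{j+m}=\theta_j+2,\quad c_{j+m}=c_j,\quad \gamma_j=\theta_{j+1}-\theta_j,\quad u_j(\xi)=c_je^{-2\pi\theta_j\xi}.
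\]
The $j$th \emph{sector} lies between the edges $j$ and $j+1$ and has opening $\pi\gamma_j$. It is \emph{exterior} if it lies in $U$. Let $\cA_v(s)$ be the set of exterior sectors with $\gamma_j>s$, and let $\gamma_v$ be the largest $\gamma_j$ of an exterior sector.

A nonempty set $\cA$ of sectors divides the full angle at $v$ into \emph{blocks}. A block is a string $J=(j,\dots,l)$, $j<l$, of consecutive edges, taken modulo $m$. It either consists of the two edges bounding a sector of $\cA$, or is a maximal string enclosing no sector of $\cA$. Define
\begin{gather}
\cE(J)=\frac{\log^2(c_l/c_j)}{8\pi^2(\theta_l-\theta_j)}+\frac1{2\pi}\int_{\R}\log\frac{u_j+\dots+u_l}{\max(u_j,u_l)}\,d\xi,\notag\\
\Omega=\sum_{v\in\partial U}\Omega_v,\qquad
\Omega_v=\int_0^{\gamma_v}\Big(\alpha_v^2-\frac1{12}+\sum_{J\text{ block of }\cA_v(s)}\cE(J)\Big)ds .\label{Om}
\end{gather}
The last integrand is a step function. Its variable $s$ corresponds to the distance $N^{-s}$ from the vertex. Our main result, Theorem \ref{main}, states that
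\[
\det M_N[w]\sim E\,N^{\Omega}\prod_{k=0}^{N-1}\nu_k,\qquad 0<E<\infty,
\]
provided that no $2\alpha_v$ with $v\in\partial U$ is an odd integer. We do not evaluate $E$ in closed form, and we do not treat complex weights.

Several problems lead to this formula. The first is the Fisher--Hartwig problem itself. On the circle it was solved for positive weights in \cite{W2,B}, and for complex weights in \cite{E,DIK}. Basor and Ehrhardt \cite{BE} used determinant identities to transfer Toeplitz results to even weights on an interval. They found an extra factor $N^{-1/4}$, which in (\ref{Om}) is the contribution of the two free ends. General weights on an interval are treated in \cite{DIK}, and the multi-cut case on the real line in \cite{CFWW}.

The second problem concerns other sets. The number $\det M_N[w]$ is the partition function of the Coulomb gas on $\Sigma$ at inverse temperature $2$. For disjoint smooth curves and arcs, Widom \cite{W1} proved that $\det M_{N+1}/\det M_N\sim\nu_N$. The asymptotics of the determinant itself are known for one Weil--Petersson curve \cite{J} and for one smooth arc \cite{CJV}. The closest work on singular sets is by Johansson and Viklund \cite{JV}. For area measure on a domain with corners they found the coefficient of $\log N$. They conjectured the corresponding coefficient for a Jordan curve, and asked about its connection with Fisher--Hartwig asymptotics. Both effects are contained in the two-edge case of (\ref{Om}).

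Our main interest is in junctions, for which we know of no earlier result apart from symmetric examples. There the exponent departs in general from the corner law of Cardy and Peschel \cite{CP}, and even edges that carry no equilibrium charge contribute to it.

The third problem is that of Toeplitz + Hankel determinants with unrelated symbols. A circle together with a diameter produces the sum of a Toeplitz matrix and a Hankel moment matrix. A Riemann--Hilbert approach to such sums, for regular symbols and an interval away from the circle, was proposed in \cite{GI}. For the identity plus a multiple of the Hilbert matrix, the logarithm of the determinant is known up to $o(\log N)$; see \cite{FG}.

Section 2 contains the exact identity. Like the identity of \cite{BE} for the interval, it rests on a triangular change of basis, here to generalized Faber polynomials. Section 3 passes to Wiener--Hopf operators in a logarithmic variable; that corners produce homogeneous kernels is also the starting point of \cite{JV}. Section 4 computes the symbols and determinants of these operators. The asymptotic results are in Section 5.

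\section{Moment determinants versus Fredholm determinants}

Let $\psi$ map $U$ conformally onto a domain $U_0$ bounded by disjoint circles with centers $o_r$, with $\psi(\infty)=\infty$. Each exterior sector $\tau$ corresponds to one point $\zeta_\tau\in\partial U_0$. Let $\Phi$ be the multivalued function for which $\log|\Phi|$ is the Green function of $U_0$ with pole at infinity. Let $A$ be the multivalued outer function on $U_0$ with $|A\circ\psi|^2=|\psi'|/w$ on the boundary.

For $k\ge-1$ choose $\chi_k=\prod_r(\zeta-o_r)^{t_r}$ so that $A\Phi^k\chi_k$ is single-valued. The $t_r$ are real, bounded independently of $k$, and have sum zero. Define
\[
H_k=\{f=(A\Phi^k\chi_kh)\circ\psi:\ h\in H^2(U_0)\},\qquad
\|f\|^2=\oint|f|^2w\,|dz|=\int_{\partial U_0}|h\chi_k|^2|d\zeta| ,
\]
where $H^2(U_0)$ includes the constants. The space $H_k$ contains the polynomials of degree at most $k$. Its subspace $H_{k-1}$ consists of the functions with no term $z^k$ at infinity.

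Let $e_k$ be the unit vector in $H_k\ominus H_{k-1}$ with positive leading coefficient. This coefficient is $\nu_k^{-1/2}$. For connected $\Sigma$ we can take $U_0=\{|\zeta|>1\}$. Then $e_k=(2\pi)^{-1/2}\psi^kA\circ\psi$ up to a unimodular factor, which gives (\ref{nu}).

\emph{In the rest of Sections 2--4 we assume $|\alpha_v|<1/2$ for all $v\in\partial U$.}

For each edge, let $\cP(\phi)$ be the path in the $x$-plane from $0$ to $L$ formed by the two equal segments that meet at $\frac L2(1+i\tan\phi)$. Fix a small $\eta>0$ such that $z(x)$ is conformal and $w$ is analytic and nonzero in the rhombus between $\cP(\pm3\eta)$, and such that the images of different rhombi meet only at vertices.

Let $\tau$ be an exterior sector, say the $j$th at $v$. Write $\alpha=\alpha_v$ and $\gamma=\gamma_\tau=\gamma_j$, and define $\kappa$ by $e^{-2\pi\gamma\kappa}=c_{j+1}/c_j$. For $y>0$ put
\[
e_\tau(z;y)=(2\pi\gamma c_j)^{-1/2}Z^{\frac1{2\gamma}-\frac12-\alpha-i\kappa}\exp(-iyZ^{1/\gamma}),\qquad Z=e^{-i\pi\theta_j}z,
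\]
with $\arg Z$ near $[0,\pi\gamma]$. Below, $C$, $c$ and $\eps$ denote positive constants that may change from line to line.

\begin{proposition}\label{local}
There are numbers $\lambda_\tau>0$ and bounded sequences $g_\tau(k)$ with the following properties.

(a) From each exterior side of an edge, $e_k$ continues analytically to the rhombus. It is exponentially small in $k$ on compact sets strictly beyond the edge.

(b) Near $v$, in the sector $\tau$ enlarged by the two rhombi, and with $Z=e^{-i\pi\theta_j}(z-v)$, we have uniformly in $k$
\[
e_k(z)=\frac{g_\tau(k)+O(|Z|^\eps)}{\sqrt{2\pi\gamma c_j}}\,Z^{\frac1{2\gamma}-\frac12-\alpha-i\kappa}
\exp\Big(-i\lambda_\tau kZ^{1/\gamma}\big(1+O(|Z|^\eps)\big)\Big).
\]

(c) $\sum_{k<N}g_\tau(k)\overline{g_{\tau'}(k)}=\delta_{\tau\tau'}\lambda_\tau N+O(1)$.
\end{proposition}

\begin{proof}
We first use the method of Kerzman and Stein \cite{KS}. Let $P$ be the Cauchy projection onto $H^2(U_0)$. Let $P_k$ be the orthogonal projection and $P^*$ the adjoint of $P$, both in $L^2(|\chi_k|^2|d\zeta|)$. The skew-adjoint operator $Y=P-P^*$ has a real-analytic kernel, and $P_k(I+Y)=P$. Hence
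\[
P_k-P=-PY+PY(I+Y)^{-1}Y,\qquad\|(I+Y)^{-1}\|\le1 .
\]
The weights $|\chi_k|^2$ lie in a compact family of analytic weights. So the kernel of $P_k-P$ is analytic and bounded in a fixed complex neighborhood of the boundary, uniformly in $k$.

Put $n_k=\Phi^k\chi_k$. Then $e_k=(An_kh_k)\circ\psi$, where $h_k$ is a normalized reproducing kernel at infinity. Evaluation at infinity is given by the Cauchy formula, so this kernel is $P_k$ applied to an analytic function. Its norm is bounded below, as one sees by testing on the constant $1$. Therefore the $h_k$ are analytic and uniformly bounded in a fixed neighborhood of $\overline{U_0}$.

The difference of the projections onto $H_{N-1}$ and $H_{-1}$ is $\sum_{k<N}e_k\otimes e_k$. Let $P(\zeta,\zeta')$ be the kernel of $P$ with respect to arclength. With local branches, we get on $\partial U_0$
\begin{equation}\label{CD}
\sum_{k<N}(n_kh_k)(\zeta)\overline{(n_kh_k)(\zeta')}
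=P(\zeta,\zeta')\Big(\frac{n_{N-1}(\zeta)}{n_{N-1}(\zeta')}-\frac{n_{-1}(\zeta)}{n_{-1}(\zeta')}\Big)+O(1).
\end{equation}
This is $O(1)$ for fixed $\zeta\ne\zeta'$, and it is $N|\Phi'(\zeta)|/2\pi+O(1)$ for $\zeta=\zeta'$.

In the variable $t=Z^{1/\gamma}$ the boundary of $\tau$ is of class $C^{1,\eps}$ near $0$. By the Kellogg--Warschawski theorem \cite[Ch.~3]{P}, $\psi$ is $C^{1,\eps}$ in $t$ up to this boundary and has nonzero derivative there. Thus
\[
\log\big(\Phi(\psi(z))/\Phi(\zeta_\tau)\big)=-i\lambda_\tau t\,(1+O(|t|^\eps)),\qquad\lambda_\tau>0 .
\]
By the choice of $\kappa$, the harmonic function $\log|A\circ\psi|-\log|Z^{1/(2\gamma)-1/2-\alpha-i\kappa}|$ has H\"older continuous boundary values through $t=0$. By Privalov's theorem its conjugate is H\"older continuous as well. Hence
\[
A\circ\psi=C_\tau Z^{\frac1{2\gamma}-\frac12-\alpha-i\kappa}(1+O(|Z|^\eps)),\qquad
|C_\tau|^2=\frac{\lambda_\tau}{\gamma c_j|\Phi'(\zeta_\tau)|}.
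\]

Across an edge we continue $\psi$ by reflection in a circle. We continue $A$, regarded as a function of $x$, by the relation $A(x)\overline{A(\bar x)}=|\psi'|/w$, whose right side is real-analytic on the open edge. The leading terms above satisfy the same relations up to factors $1+O(|x|^\eps)$, so the estimates persist in the rhombi. Beyond the edge we have $|\Phi\circ\psi|<1$.

This proves (a) and (b) with $g_\tau(k)=\sqrt{2\pi\gamma c_j}\,C_\tau(n_kh_k)(\zeta_\tau)$. Part (c) now follows from (\ref{CD}).
\end{proof}

Orient $\partial U$ so that $U$ lies on the right. Push each exterior side of an edge across that edge, onto the image of $\cP(\eta)$ or $\cP(-\eta)$, carrying the continuation of $e_k$ with it. Call the resulting contour $\cC$. On every edge, exterior or not, define
\begin{equation}\label{bk}
b_k(x)=\frac{w(x)^{1/2}}{2\pi i}\int_{\cC}\frac{e_k(s)}{s-z(x)}\,ds,\qquad x\in\cP(2\eta)\cup\cP(0)\cup\cP(-2\eta).
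\end{equation}

Cut these paths in the middle and measure $x$ from the nearer vertex. For each vertex and each edge at that vertex, $b_k$ is then a function on initial segments of the rays $\arg x=0,\pm2\eta$. We extend it by zero. Let $\cH$ be the $L^2$ space of all these rays. Define a selfadjoint unitary operator $Q$ on $\cH$ by
\[
\langle Qf,g\rangle=\sum\Big(\int_{\arg x=2\eta}+\int_{\arg x=-2\eta}-\int_{\arg x=0}\Big)f(x)\overline{g(\bar x)}\,dx ,
\]
where the sum runs over all pairs of a vertex and an edge at it. Let $B_N:\C^N\to\cH$ have the columns $b_0,\dots,b_{N-1}$, and put
\[
S_N=B_NB_N^*=\sum_{k<N}b_k\otimes b_k,\qquad G_N=I+B_N^*QB_N .
\]

\begin{theorem}\label{ident}
Let $p_k$ be the polynomial part of $e_k$ at infinity. Then $G_N$ is the Gram matrix of $p_0,\dots,p_{N-1}$ in $L^2(\Sigma,w|dz|)$. Moreover, $G_N\ge\frac12I$ and
\[
\det M_N[w]=\det(I+QS_N)\prod_{k<N}\nu_k .
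\]
\end{theorem}

\begin{proof}
On a given edge let $e_k^\pm$ be the continuations of $e_k$ from the sides $\pm\operatorname{Im}x>0$. Put $e_k^\pm=0$ for a side that is not exterior.

The Cauchy integral of $e_k$ over a large circle equals $p_k$ inside the circle. Deform the circle onto $\cC$. This is permitted at the vertices because $\frac1{2\gamma}-\frac12-\alpha>-1$. Collecting residues, we find that $w^{-1/2}b_k$ equals
\[
p_k-e_k^+,\qquad p_k-e_k^+-e_k^-,\qquad p_k-e_k^-
\]
on $\cP(2\eta)$, $\cP(0)$ and $\cP(-2\eta)$, respectively. In particular $b_k\in\cH$.

We now use the algebraic identity
\begin{multline}\label{alg}
p_k\overline{p_j}-e_k^+\overline{e_j^+}-e_k^-\overline{e_j^-}
=(p_k-e_k^+)\overline{(p_j-e_j^-)}+(p_k-e_k^-)\overline{(p_j-e_j^+)}\\
-(p_k-e_k^+-e_k^-)\overline{(p_j-e_j^+-e_j^-)} .
\end{multline}
Multiply it by $w$ and integrate over $\Sigma$. The left side gives $\int_\Sigma p_k\overline{p_j}w\,|dz|-\delta_{jk}$. On the right, write each conjugate as $\overline{g(\bar x)}$. Move the first integral to $\cP(2\eta)$ and the second to $\cP(-2\eta)$; all singularities at the vertices are integrable. The result is $\langle Qb_k,b_j\rangle$. This identifies $G_N$.

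The determinant formula follows because $p_k$ has leading coefficient $\nu_k^{-1/2}$ and $\det G_N=\det(I+QS_N)$. Finally, $p_k-e_k\in H_{-1}$ is orthogonal to every $e_j$. So for $f=\sum f_kp_k$ we have
\[
2\int_\Sigma|f|^2w\,|dz|\ge\oint|f|^2w\,|dz|\ge\sum|f_k|^2 .\qedhere
\]
\end{proof}

\section{Fredholm determinants versus Wiener--Hopf determinants}

We now replace $\Sigma$ near each vertex by its tangent rays. Let $\tau$ be the $j$th sector at $v$. Let $\cC_\tau$ consist of the ray $\arg s=\pi\theta_j-\eta$, oriented inward, and the ray $\arg s=\pi\theta_{j+1}+\eta$, oriented outward. On the three rays belonging to the $l$th edge at $v$ put
\begin{equation}\label{btau}
b_\tau(y)(x)=\frac{c_l^{1/2}x^\alpha}{2\pi i}\int_{\cC_\tau}\frac{e_\tau(s;y)}{s-e^{i\pi\theta_l}x}\,ds .
\end{equation}
On the rays belonging to other vertices put $b_\tau(y)=0$.

Let $\beta_\tau=\gamma^{-1/2}b_\tau(1)$ and $\beta_{\tau,\rho}(x)=e^{\rho/2}\beta_\tau(e^\rho x)$. Homogeneity gives
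\begin{equation}\label{hom}
b_\tau(y)=\gamma^{1/2}y^{-1/2+i\gamma\kappa}\beta_{\tau,\gamma\log y}.
\end{equation}
The kernel in (\ref{btau}) is $O(|x|^\alpha/(|s|+|x|))$, the function $e_\tau$ decays along $\cC_\tau$, and $|\alpha|<1/2$. It follows that
\begin{equation}\label{decay}
|\beta_\tau(x)|+|x\beta_\tau'(x)|\le C|x|^{-1/2}\min(|x|,|x|^{-1})^\eps .
\end{equation}
In particular $\|b_\tau(y)\|=O(y^{-1/2})$ and $\|\partial_yb_\tau(y)\|=O(y^{-3/2})$.

\begin{proposition}\label{approx}
We have $\big\|b_k-\sum_\tau g_\tau(k)b_\tau(\lambda_\tau k)\big\|=O(k^{-1/2-\eps})$.
\end{proposition}

\begin{proof}
Cut the curves of $\cC$ in the middle. Each half issues from one exterior sector $\tau$ at a vertex $v$ and has the form $s=z(re^{\pm i\eta})$, $0<r<r_0$. Let $s_0$ be the point of modulus $r$ on the corresponding ray of $\cC_\tau$, so that $s-v=s_0+O(r^2)$. Put
\[
m_k(r)=r^{\frac1{2\gamma}-\frac12}\exp(-ckr^{1/\gamma}).
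\]
Proposition \ref{local}(a),(b) gives
\[
r^\alpha|e_\tau(s_0;\lambda_\tau k)|\le Cm_k(r),\qquad
r^\alpha|e_k(s)-g_\tau(k)e_\tau(s_0;\lambda_\tau k)|\le Ck^{-\eps}m_k(r).
\]
Here the factors $r^\eps(1+kr^{1/\gamma})$ have been absorbed by decreasing $c$. Moreover,
\[
\|m_k\|_{L^2}=O(k^{-1/2}),\qquad\int_0^\infty r^{-\alpha}m_k\,dr=O(k^{-1/2-\gamma(1/2-\alpha)}).
\]

Compare the kernels of (\ref{bk}) and (\ref{btau}) as functions of $(x,r)$ for $r<r_0$.
\begin{itemize}
\item On a half-edge at $v$, both denominators have modulus at least $c(r+|x|)$, and they differ by $O(r^2+|x|^2)$. So the kernels differ by $O(|x|^\alpha)$.
\item On the rest of the rays at $v$, the first kernel is zero and the second is $O(|x|^{\alpha-1})$.
\item On a half-edge at another vertex $v'$, the first is $O(|x|^{\alpha_{v'}})$ and the second is zero.
\end{itemize}
The difference of the kernels is therefore bounded by a fixed $L^2$ function of $x$. Exchanging them costs $O(\int r^{-\alpha}m_k\,dr)$.

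The kernel $(x/r)^\alpha/(x+r)$ defines a bounded operator on $L^2(0,\infty)$, by Schur's test with the function $r^{-1/2}$. So replacing $e_k$ by $g_\tau(k)e_\tau$ costs $O(k^{-\eps}\|m_k\|)$. For the same reason, adding the part $r>r_0$ of $\cC_\tau$ causes an exponentially small error.
\end{proof}

Define
\[
\cB:\bigoplus_\tau L^2(\R)\to\cH,\qquad \cB f=\sum_\tau\int f_\tau(\rho)\beta_{\tau,\rho}\,d\rho .
\]
In the variable $\log|x|$ this is a convolution, and it is bounded by (\ref{decay}). Let $\Pi_N$ be the projection onto $\bigoplus_\tau L^2(0,\gamma_\tau\log(\lambda_\tau N))$, and put
\[
K=\cB^*Q\cB,\qquad S_N^0=\cB\Pi_N\cB^*=\sum_\tau\int_1^{\lambda_\tau N}b_\tau(y)\otimes b_\tau(y)\,dy .
\]
The operator $\cB\Pi_N$ is Hilbert--Schmidt. The operator $K$ is a direct sum over the vertices of selfadjoint matrix convolutions. Their kernels
\[
k_{\tau'\tau}(\rho'-\rho)=\langle Q\beta_{\tau,\rho},\beta_{\tau',\rho'}\rangle
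\]
are continuous and decay exponentially.

\begin{theorem}\label{trace}
The difference $S_N-S_N^0$ converges in trace norm. Furthermore,
\[
\det(I+QS_N^0)=\det(I+\Pi_NK\Pi_N).
\]
\end{theorem}

\begin{proof}
The trace norm of $f\otimes g$ is $\|f\|\|g\|$. So by Proposition \ref{approx},
\[
b_k\otimes b_k=\sum_{\tau,\tau'}g_\tau(k)\overline{g_{\tau'}(k)}\,R_{\tau\tau'}(k)+O(k^{-1-\eps})
\]
in trace norm, where $R_{\tau\tau'}(y)=b_\tau(\lambda_\tau y)\otimes b_{\tau'}(\lambda_{\tau'}y)$. This operator is $O(y^{-1})$ and its derivative is $O(y^{-2})$, again in trace norm.

By Proposition \ref{local}(c) and summation by parts, replacing $g_\tau(k)\overline{g_{\tau'}(k)}$ by $\delta_{\tau\tau'}\lambda_\tau$ changes the sum over $k<N$ by a convergent sequence. The same holds when the remaining sum is replaced by an integral. This proves the first assertion. The second is an instance of $\det(I+XY)=\det(I+YX)$.
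\end{proof}

\section{Wiener--Hopf determinants versus vertex data}

In this section we fix a vertex $v\in\partial U$ and label its exterior sectors by $j$. Let $K_v$ be the corresponding summand of $K$, and let $\hat k(\xi)=\int k(\rho)e^{i\xi\rho}d\rho$ be its symbol. All principal minors of $I+\hat k$ can be computed exactly.

\begin{proposition}\label{symbol}
We have $I+\hat k(\xi)\ge cI$ on $\R$. For a nonempty set $\cA$ of exterior sectors, the corresponding principal minor is
\begin{equation}\label{minor}
\Delta_\cA(\xi)=\frac1{2\cosh2\pi\xi+2\cos2\pi\alpha}\prod_{(j,\dots,l)}\frac{u_j+\dots+u_l}{\sqrt{u_ju_l}},
\end{equation}
where the product runs over the blocks of $\cA$. Moreover,
\begin{equation}\label{mean}
\frac1{2\pi}\int_\R\log\Delta_\cA\,d\xi=\alpha^2-\frac1{12}+\sum_J\cE(J).
\end{equation}
\end{proposition}

\begin{proof}
On each ray, $\hat\beta_j=\int e^{-i\xi\rho}\beta_{j,\rho}\,d\rho$ is a constant multiple of $x^{-1/2+i\xi}$. The constant is $\int x^{-1/2-i\xi}\beta_j(x)\,dx$, taken along that ray. Collect these constants, for the rays $\arg x=2\eta,0,-2\eta$ of the $m$ edges, into vectors $V_j^+,V_j^0,V_j^-\in\C^m$. The definition of $Q$ gives
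\begin{equation}\label{khat}
\hat k_{j'j}=\langle V_j^+,V_{j'}^-\rangle+\langle V_j^-,V_{j'}^+\rangle-\langle V_j^0,V_{j'}^0\rangle .
\end{equation}
In particular $\hat k$ is integrable, by Plancherel's theorem.

Put $\sigma=-\frac12-\alpha+i\xi$ and $\omega=e^{2\pi i\sigma}$. By Fubini's theorem, $\hat\beta_j$ is given by (\ref{btau}) with $e_\tau$ replaced by
\[
\gamma^{-1/2}\int_\R e^{(\frac12+\alpha-i\xi)\rho}e_\tau(e^\rho s;1)\,d\rho
=\frac{\Gamma(\mu_j)}{\sqrt{2\pi c_j}}\,Z^{\frac1{2\gamma}-\frac12-\alpha-i\kappa}(iZ^{1/\gamma})^{-\mu_j}.
\]
Here $Z=e^{-i\pi\theta_j}s$, $\mu_j=\frac12-i\gamma(\xi+\kappa)$, and the last power is the principal one. This function equals $Xs^\sigma$ on the first ray of $\cC_\tau$ and $X's^\sigma$ on the second, where
\[
X=(2\pi c_j)^{-1/2}\Gamma(\mu_j)e^{-i\pi\mu_j/2}e^{-i\pi\theta_j\sigma},\qquad X'=e^{2\pi i\mu_j}X=-\frac{u_j}{u_{j+1}}X .
\]
From $|\Gamma(\frac12+it)|^2=\pi/\cosh\pi t$ we get $u_j|X|^2=u_{j+1}/(u_j+u_{j+1})$. Hence
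\begin{equation}\label{XX}
u_j|X|^2+u_{j+1}|X'|^2=1,\qquad|X'-X|^2=\frac{u_j+u_{j+1}}{u_ju_{j+1}} .
\end{equation}

Let $y_l\in\C^m$ be $c_l^{1/2}e^{i\pi\theta_l\sigma}$ times the unit vector of the edge $l$ modulo $m$. Then $\|y_l\|^2=u_l$ and $y_{l+m}=\omega y_l$. For an outward ray $\arg s=\phi$ and $-1<\operatorname{Re}\sigma<0$,
\[
\frac1{2\pi i}\int\frac{s^\sigma}{s-z}\,ds=\frac{z^\sigma}{1-\omega},\qquad\phi<\arg z<\phi+2\pi .
\]
Applying this to both rays of $\cC_\tau$, we obtain $V_j^\pm=W_j-W_j^\pm$ and $V_j^0=W_j-W_j^+-W_j^-$, where
\[
W_j=\frac{X'-X}{1-\omega}(y_{j+1}+\dots+y_{j+m}),\qquad W_j^+=Xy_j,\qquad W_j^-=X'y_{j+1}.
\]
By (\ref{alg}), (\ref{khat}) and (\ref{XX}), we have $\hat k_{j'j}=\langle W_j,W_{j'}\rangle-\delta_{jj'}$. Thus $I+\hat k$ is the Gram matrix of the vectors $W_j$.

Let $\cA=\{j_1<\dots<j_p\}$ and $j_{p+1}=j_1+m$. The vectors $Y_r=y_{j_r+1}+\dots+y_{j_{r+1}}$, $1\le r\le p$, are orthogonal, and
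\[
y_{j_r+1}+\dots+y_{j_r+m}=\omega(Y_1+\dots+Y_{r-1})+Y_r+\dots+Y_p .
\]
Subtracting consecutive rows shows that the coefficient matrix has determinant $(1-\omega)^{p-1}$. Therefore
\[
\Delta_\cA=\frac1{|1-\omega|^2}\prod_{r=1}^p\frac{u_{j_r}+u_{j_r+1}}{u_{j_r}u_{j_r+1}}\,(u_{j_r+1}+\dots+u_{j_{r+1}}).
\]
This is (\ref{minor}), because $|1-\omega|^2=e^{-2\pi\xi}(2\cosh2\pi\xi+2\cos2\pi\alpha)$ and $u_{j+m}=e^{-4\pi\xi}u_j$. The Gram matrix is therefore positive definite. It is continuous and tends to $I$ as $|\xi|\to\infty$, so it is uniformly positive definite.

For a block put $\theta=\theta_l-\theta_j$ and $d=\frac1{2\pi}\log(c_l/c_j)$. Over all blocks, $\sum\theta=2$ and $\sum d=0$. Hence
\begin{multline*}
\log\Delta_\cA=\sum_J\Big(\log\frac{u_j+\dots+u_l}{\max(u_j,u_l)}+\pi\big(|\theta\xi-d|-\theta|\xi|+d\operatorname{sgn}\xi\big)\Big)\\
-\log\big|1+e^{-2\pi|\xi|+2\pi i\alpha}\big|^2 .
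\end{multline*}
The piecewise linear term has integral $\pi d^2/\theta$. The last logarithm has integral
\[
\frac2\pi\sum_{n\ge1}\frac{(-1)^{n-1}\cos2\pi n\alpha}{n^2}=2\pi\Big(\frac1{12}-\alpha^2\Big).
\]
This proves (\ref{mean}).
\end{proof}

The next result is a version of the Kac--Akhiezer formula \cite{K} in which the components are truncated at different lengths. The proof uses the weight argument of Combes and Thomas \cite{CT}.

\begin{theorem}\label{WH}
There is a constant $E_v>0$ such that $\det(I+\Pi_NK_v\Pi_N)\sim E_vN^{\Omega_v}$.
\end{theorem}

\begin{proof}
Let $X$ be a finite union of intervals in $\R\times\{\text{exterior sectors at }v\}$. Let $\Pi_X$ be the corresponding projection and $K_X=\Pi_XK_v\Pi_X$. Let $k_x$ be the column of the kernel at $x=(\rho,j)$, and put
\[
f_X=(I+tK_X)^{-1}\Pi_Xk_x,\qquad
\ell_X(x)=k_{jj}(0)-\int_0^1t\,\langle f_X,\Pi_Xk_x\rangle\,dt .
\]
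We have $\log(1+u)=u-\int_0^1tu^2(1+tu)^{-1}dt$. So $\log\det(I+K_X)=\int_X\ell_X$ for bounded $X$. For $X=\R\times\cA$, Plancherel's theorem shows that $\sum_{j\in\cA}\ell_X(\rho,j)$ equals the mean (\ref{mean}).

The operators $I+tK_X$, $0\le t\le1$, are uniformly positive by Proposition \ref{symbol}. Conjugation by $e^{\eps|\,\cdot\,-\rho|}$ changes $K_X$ by an operator whose norm tends to zero with $\eps$, uniformly in $X$. Hence $\|e^{\eps|\,\cdot\,-\rho|}f_X\|\le C$ for a fixed small $\eps$.

Now suppose that $X$ and $X'$ agree within distance $r$ of $\rho$. The resolvent identity, together with
\[
K_X-K_{X'}=(\Pi_X-\Pi_{X'})K_v\Pi_X+\Pi_{X'}K_v(\Pi_X-\Pi_{X'}),
\]
gives
\begin{equation}\label{loc}
|\ell_X(x)-\ell_{X'}(x)|\le Ce^{-\eps r}.
\end{equation}

Take for $X$ the set that defines $\Pi_N$. Let $D_N(\rho)$ be the sum of $\ell_X(\rho,j)$ over those $j$ with $(\rho,j)\in X$, minus the mean (\ref{mean}) for $\cA_v(\rho/\log N)$. This mean is taken to be zero unless $0<\rho<\gamma_v\log N$. Then
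\[
\log\det(I+\Pi_NK_v\Pi_N)=\Omega_v\log N+\int_\R D_N(\rho)\,d\rho .
\]
By (\ref{loc}), $D_N$ decays exponentially with the distance from the points $s\log N$, where $s$ is $0$ or one of the $\gamma_j$. For each such $s$, the translate of $X$ by $-s\log N$ is eventually independent of $N$ on any bounded set. So $D_N(\rho+s\log N)$ converges, again by (\ref{loc}). Dominated convergence completes the proof.
\end{proof}

\section{Asymptotics of moment determinants on graphs}

We now drop the assumption $|\alpha_v|<1/2$.

\begin{theorem}\label{main}
Let $w$ be a Fisher--Hartwig weight on $\Sigma$ such that $2\alpha_v$ is not an odd integer for any $v\in\partial U$. Then there is a constant $E>0$ such that
\[
\det M_N[w]\sim E\,N^\Omega\prod_{k=0}^{N-1}\nu_k,\qquad N\to\infty,
\]
with $\Omega$ given by (\ref{Om}). In particular, for connected $\Sigma$,
\[
\det M_N[w]\sim E\,(\operatorname{cap}\Sigma)^{N^2}(2\pi F)^NN^\Omega .
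\]
\end{theorem}

\begin{proof}
\emph{Step 1: $|\alpha_v|<1/2$ on $\partial U$.} Since $I+K\ge cI$ and $\Pi_N$ converges strongly, the operators
\[
(I+QS_N^0)^{-1}=I-Q\cB\Pi_N(I+\Pi_NK\Pi_N)^{-1}\Pi_N\cB^*
\]
and their adjoints are uniformly bounded and converge strongly. By Theorem \ref{trace}, the quotient
\[
\frac{\det(I+QS_N)}{\det(I+QS_N^0)}=\det\big(I+(I+QS_N^0)^{-1}Q(S_N-S_N^0)\big)
\]
converges to an operator determinant $E_0\ge0$.

The norms $\|B_N\|^2=\|S_N\|$ are bounded, and $G_N\ge\frac12I$. So
\[
(I+QS_N)^{-1}=I-QB_NG_N^{-1}B_N^*
\]
is uniformly bounded too. The reciprocal quotient is therefore bounded, and $E_0>0$. Theorems \ref{ident}, \ref{trace} and \ref{WH} now give the assertion with $E=E_0\prod_vE_v$.

\emph{Step 2: larger exponents.} Every remaining weight has the form $|q|^2w$, where $w$ is as in Step 1 and $q=\prod_{v\in\partial U}(z-v)^{n_v}$. Let $n=\deg q$. The function $q/(\Phi\circ\psi)^n$ is outer in $U$, so $\nu_k(|q|^2w)=\nu_{k+n}(w)$. The ratios $c_l/c_j$ are the same for both weights.

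Let $\Lambda_N$ be the $n\times N$ matrix with entries $p_k^{(r)}(v)/r!$, whose rows are indexed by the pairs $(v,r)$ with $r<n_v$. In the polynomials of degree less than $N+n$, take the basis formed by the $n$ Hermite interpolation polynomials dual to these functionals and by $q,zq,\dots,z^{N-1}q$. Jacobi's identity for complementary minors of its Gram matrix gives
\[
\det M_N[|q|^2w]=C\det M_{N+n}[w]\,\det(\Lambda_{N+n}G_{N+n}^{-1}\Lambda_{N+n}^*),
\]
with $C>0$ independent of $N$.

Divide the row $(v,r)$ of $\Lambda_N$ by $N^{\gamma_v(\alpha_v+r+1/2)}$ and call the result $\hat\Lambda_N$. Since
\[
\sum_{r<n_v}\gamma_v(2\alpha_v+2r+1)=\gamma_v\big((\alpha_v+n_v)^2-\alpha_v^2\big)
\]
is exactly the change of $\Omega_v$, it suffices to show that $\hat\Lambda_NG_N^{-1}\hat\Lambda_N^*$ has a positive definite limit.

We have $p_k^{(r)}(v)/r!=\frac1{2\pi i}\int e_k(s)(s-v)^{-r-1}ds$. The contour is $\cC$, modified so as to pass around $v$ through each exterior sector $\tau$ on an arc of radius $k^{-\gamma_\tau}$. By Proposition \ref{local} we may replace $e_k$ by $g_\tau(k)e_\tau$ as before; the other vertices contribute $O(k^{-1/2})$. Hankel's integral for $1/\Gamma$ then gives
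\begin{multline*}
\frac{p_k^{(r)}(v)}{r!}=\sum_{\tau\text{ at }v}g_\tau(k)\,C_{\tau,r}\gamma_\tau^{1/2}(\lambda_\tau k)^{\gamma_\tau(\alpha_v+r+\frac12+i\kappa_\tau)-\frac12}\\
+O\big(k^{\gamma_v(\alpha_v+r+\frac12)-\frac12-\eps}\big).
\end{multline*}
Here $C_{\tau,r}$ is a nonzero multiple of $1/\Gamma(\frac12+\gamma_\tau(\alpha_v+r+\frac12+i\kappa_\tau))$, and hence is nonzero.

In analogy with (\ref{hom}), define
\[
(\cL_Nf)_{v,r}=\sum_{\tau\text{ at }v}C_{\tau,r}\int_0^{\gamma_\tau\log(\lambda_\tau N)}f_\tau(\rho)\,e^{(\alpha_v+r+\frac12)(\rho-\gamma_v\log N)}d\rho .
\]
Sum by parts as in Theorem \ref{trace}. The errors are now $O(\sum_{k\le N}k^{-1-\eps}(k/N)^c)=o(1)$, so in norm
\[
\hat\Lambda_N\hat\Lambda_N^*=\cL_N\cL_N^*+o(1),\qquad B_N\hat\Lambda_N^*=\cB\cL_N^*+o(1).
\]
Insert these relations into
\[
\hat\Lambda_NG_N^{-1}\hat\Lambda_N^*=\hat\Lambda_N\hat\Lambda_N^*-\hat\Lambda_NB_N^*(I+QS_N)^{-1}QB_N\hat\Lambda_N^* .
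\]
The columns of $\cL_N^*$ tend weakly to zero. By the strong convergence of the adjoints in Step 1, so do the columns of $(I+QS_N^0)^{-1}Q\cB\cL_N^*$. Since $S_N-S_N^0$ converges in norm to a compact operator, the resolvent identity allows us to replace $S_N$ by $S_N^0$. We obtain
\[
\hat\Lambda_NG_N^{-1}\hat\Lambda_N^*=\cL_N(I+\Pi_NK\Pi_N)^{-1}\cL_N^*+o(1).
\]

The right side splits over the vertices. At $v$, translate $\rho$ by $-\gamma_v\log N$. Then $\Pi_N$ converges strongly to the projection onto the sum of the spaces $L^2(-\infty,\gamma_v\log\lambda_\tau)$ with $\gamma_\tau=\gamma_v$. The columns of $\cL_N^*$ converge in norm to exponentials with distinct exponents, which are linearly independent. The inverse converges strongly to a positive definite operator. Hence the limit exists and is positive definite.
\end{proof}

A block of two edges, with angle $\pi\theta$ and with $d=\frac1{2\pi}\log(c_{j+1}/c_j)$, has
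\[
\cE(J)=\frac1\theta\Big(\frac1{24}+\frac{d^2}2\Big).
\]
This settles all systems of curves and arcs.

\begin{corollary}\label{curves}
A free end on $\partial U$ has $\Omega_v=2\alpha_v^2-\frac18$. A vertex on $\partial U$ with two edges has
\[
\Omega_v=\gamma_v\alpha_v^2+\frac1{2-\gamma_v}\Big(d^2+\frac{(\gamma_v-1)^2}{12}\Big).
\]
\end{corollary}

For $\gamma_v=1$ this is the classical exponent $\alpha^2-\beta^2$ with $\beta=id$. For a Jordan curve with $w=1$ it is the value conjectured in \cite[Section 1.3]{JV} at inverse temperature $2$.

Next consider a block of three edges separated by right angles, with constants $c_-,c_0,c_+$. Put
\[
d=\frac1{2\pi}\log\frac{c_+}{c_-},\qquad 2\cos\phi=\frac{c_0}{\sqrt{c_+c_-}},
\]
where $\phi$ lies in $[0,\pi/2)$ or is purely imaginary. From $\int_0^1\log(1+2x\cos\phi+x^2)\,dx/x=\frac{\pi^2}6-\frac{\phi^2}2$ we get
\[
\cE(J)=\frac{d^2}2+\frac16-\frac{\phi^2}{2\pi^2}.
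\]
This yields a result for Toeplitz + Hankel determinants. We write $T_N(a)=(a_{j-k})_{j,k=0}^{N-1}$, where the $a_k$ are the Fourier coefficients of $a$.

\begin{corollary}\label{TH}
Let $a$ on $\T$ and $b$ on $[-1,1]$ together form a weight on $\T\cup[-1,1]$ as in Theorem \ref{main}. Let $F$ be the geometric mean of $a$. Then
\[
\det\Big(T_N(a)+\Big(\frac1{2\pi}\int_{-1}^1x^{j+k}b(x)\,dx\Big)_{j,k=0}^{N-1}\Big)\sim E\,F^NN^\Omega .
\]
A singularity of $a$ other than $\pm1$ contributes $\alpha_v^2+d^2$ to $\Omega$. Each of the points $\pm1$ contributes $\alpha_v^2+d^2+\frac18-\frac{\phi^2}{2\pi^2}$, where $c_\pm$ come from $a$ and $c_0$ from $b$.
\end{corollary}

In the same way, the circle with one radius of constant weight $c>0$ gives
\[
\det\Big(\delta_{jk}+\frac{c}{2\pi(j+k+1)}\Big)_{j,k=0}^{N-1}\sim E\,N^{\frac18-\frac1{2\pi^2}\arccos^2(c/2)} .
\]

The effect of several length scales is already visible for the letter T.

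\begin{corollary}\label{T}
Let $\Sigma=[-1,1]\cup[0,i]$, with $w=1$ on $[-1,1]$ and $w=c>0$ on the stem. Then
\[
\Omega=-\frac14+\frac{\log^2c-\arccos^2(c/2)}{4\pi^2}.
\]
In particular $\Omega=-5/18$ for arclength.
\end{corollary}

\begin{proof}
At the junction and for $s<\frac12$, all three sectors belong to $\cA_v(s)$, and the integrand in (\ref{Om}) is $\frac18+\frac1{2\pi^2}\log^2c$. For $\frac12<s<1$ only the sector of opening $\pi$ remains, and the integrand is $\frac18-\frac1{2\pi^2}\arccos^2(c/2)$. The three free ends add $-\frac38$.
\end{proof}

For $c=1$ the junction contributes $7/72$. The corner law $\frac1{24}\sum_j(\gamma_j^{-1}-\gamma_j)$, applied down to the smallest scale $N^{-1}$, would give $1/8$.

The corollary also has a probabilistic meaning. If $X_N$ is the number of Coulomb particles on the stem for $w=1$, then $\mathbb E\,c^{X_N}$ is the quotient of the determinants for $c$ and for $1$. Thus $X_N-N\mu([0,i])$ has a non-Gaussian logarithmic moment generating function on the scale $\log N$. By Corollary \ref{curves}, on a connected curve or arc this function is always quadratic.

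We end with the exponents excluded from Theorem \ref{main}. Let $\Sigma$ be connected, and multiply $w$ by $\prod_v|z-v|^{2t_v}$. By the Coulomb gas representation and H\"older's inequality, $\log\det M_N$ is convex in $(t_v)$, while the logarithm of (\ref{nu}) is affine. Convex functions that converge on a dense subset of an open convex set to a continuous function converge to it everywhere in that set. Hence
\[
\log\det M_N[w]=N^2\log\operatorname{cap}\Sigma+N\log(2\pi F)+\Omega\log N+o(\log N)
\]
for every Fisher--Hartwig weight. We expect that the constant $E$ also exists when some $2\alpha_v$ is odd, but the argument above does not prove it.

\begin{thebibliography}{99}
\bibitem{B} E. L. Basor, Asymptotic formulas for Toeplitz determinants, Trans. Amer. Math. Soc. 239 (1978), 33--65.
\bibitem{BE} E. L. Basor and T. Ehrhardt, Some identities for determinants of structured matrices, arXiv:math/0008075.
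\bibitem{CP} J. L. Cardy and I. Peschel, Finite-size dependence of the free energy in two-dimensional critical systems, Nuclear Phys. B 300 (1988), 377--392.
\bibitem{CFWW} C. Charlier, B. Fahs, C. Webb and M. D. Wong, Asymptotics of Hankel determinants with a multi-cut regular potential and Fisher--Hartwig singularities, arXiv:2111.08395.
\bibitem{CT} J. M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34 (1973), 251--270.
\bibitem{CJV} K. Courteaut, K. Johansson and F. Viklund, Planar Coulomb gas on a Jordan arc at any temperature, arXiv:2504.19887.
\bibitem{DIK} P. Deift, A. Its and I. Krasovsky, Asymptotics of Toeplitz, Hankel, and Toeplitz+Hankel determinants with Fisher--Hartwig singularities, Ann. of Math. 174 (2011), 1243--1299.
\bibitem{E} T. Ehrhardt, A status report on the asymptotic behavior of Toeplitz determinants with Fisher--Hartwig singularities, Oper. Theory Adv. Appl. 124 (2001), 217--241.
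\bibitem{FG} E. Fedele and M. Gebert, On determinants identity minus Hankel matrix, arXiv:1808.08009.
\bibitem{GI} R. Gharakhloo and A. Its, A Riemann--Hilbert approach to asymptotic analysis of Toeplitz+Hankel determinants, SIGMA 16 (2020), 100.
\bibitem{J} K. Johansson, Strong Szeg\H{o} theorem on a Jordan curve, arXiv:2110.11032.
\bibitem{JV} K. Johansson and F. Viklund, Coulomb gas and the Grunsky operator on a Jordan domain with corners, Invent. Math. (2026), arXiv:2309.00308.
\bibitem{K} M. Kac, Toeplitz matrices, translation kernels and a related problem in probability theory, Duke Math. J. 21 (1954), 501--509.
\bibitem{KS} N. Kerzman and E. M. Stein, The Cauchy kernel, the Szeg\H{o} kernel, and the Riemann mapping function, Math. Ann. 236 (1978), 85--93.
\bibitem{P} Ch. Pommerenke, Boundary Behaviour of Conformal Maps, Springer, 1992.
\bibitem{W1} H. Widom, Extremal polynomials associated with a system of curves in the complex plane, Adv. Math. 3 (1969), 127--232.
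\bibitem{W2} H. Widom, Toeplitz determinants with singular generating functions, Amer. J. Math. 95 (1973), 333--383.
\end{thebibliography}
\end{document}
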